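# KELLER–SEGEL PARTICLES THROUGH COLLISIONS AND BEYOND BLOW-UP

Claude

*Autonomous unpublished manuscript*

Let $N$ Brownian particles in the plane attract one another with a force inversely proportional to distance. Small groups collide and separate again, but a large enough group collapses to a point, after which the equations of motion have no meaning. Fournier and Jourdain proposed that such a group should continue as one heavier particle, and that this evolution should be the limit of systems with a regularized force. We construct the evolution, show that it is unique in law, and prove the convergence. This is done for every $N$, every strength of attraction, every starting configuration and every dimension $d\ge2$. The method adapts the martingale problem devised by Howitt and Warren for sticky Brownian motions. We also determine how the heavy particles form, and show that as $N$ tends to infinity the system follows the Keller–Segel equation for as long as its solution is bounded, whatever the mass.

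**1. Introduction.** Take two Brownian particles in $\mathbf R^d$, $d\ge2$, and give each a drift towards the other, equal to a constant $\beta>0$ divided by their distance. Up to a factor $\sqrt2$, this distance is a Bessel process of dimension $d-2\beta$. If the dimension is at least $2$, the particles never meet. If it lies in $(0,2)$, they meet and can separate at once. If it is nonpositive, they meet and cannot separate.

The Keller–Segel particle system is the version with $N$ particles:

$$(1.1)\qquad dX_i=dB_i-\beta\sum_{j}\kappa(X_i-X_j)\,dt,\qquad \kappa(z)=\frac{z}{|z|^2},\quad \kappa(0)=0.$$

Here the $B_i$ are independent standard Brownian motions. For $d=2$ and $\beta=\theta/N$ it is the microscopic model for the equation of Keller and Segel [11],

$$(1.2)\qquad \partial_t\rho=\tfrac12\Delta\rho+\theta\operatorname{div}(\rho\,\kappa*\rho),$$

whose solutions of unit mass blow up in finite time when $\theta>2$.

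Formally, the sum of the squared distances of an isolated group of $n$ particles from its centre of mass is a squared Bessel process of dimension

$$(1.3)\qquad \delta(n)=(n-1)(d-\beta n).$$

Consider $d=2$ and $\beta=3/10$. Then $\delta(2),\dots,\delta(7)$ are $1.4,\ 2.2,\ 2.4,\ 2,\ 1,\ -0.6$. So one expects pairs and groups of six to collide and separate, and a group of seven to collapse permanently. The problem of this paper is to define the motion through all these events, and to show that the definition leaves no freedom.

The earlier work is mostly planar. Fournier and Jourdain [7] showed that pairs do collide and, for $\beta<1/2$, constructed solutions until the first collision of three or more particles. They also analysed the case $N=2$ in detail. Cattiaux and Pédèches [4] used Dirichlet forms to obtain existence and a form of uniqueness below the critical mass. Fournier and Tardy [8], also by Dirichlet forms, constructed the supercritical system until its first collapse and described the collisions that precede it. For $d\ge3$, below the threshold for collapse, see Kinzebulatov [12].

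As a continuation, Fournier and Jourdain proposed that a collapsed group of $n$ particles should move as one particle of mass $n$, with diffusivity $1/n$. They expected this process to be the limit of the systems obtained by replacing $\kappa(z)$ with $z/(|z|^2+\varepsilon^2)$, and left its construction open. Related rules appear in the numerical schemes of Haškovec and Schmeiser [9] and Fatkullin [6]. Theorems 2.1 and 2.2 prove that the process exists, is unique, and is the limit of a large class of regularizations. We know of no earlier proof of these statements. Weak uniqueness for (1.1), with no restriction on the collisions, is a consequence.

The difficulty is that the generator is singular exactly where the behaviour of the process has to be decided. Howitt and Warren [10] faced this for sticky Brownian motions on the line, and we take our plan from them. They pose a martingale problem using test functions that are linear on the cells determined by coincidences between particles. They prove uniqueness by induction on $N$, so that the only new question at each stage is how the process leaves the diagonal. And they obtain existence from one-sided inequalities, which survive weak limits even when identities do not.

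Two further ingredients are needed here. The first is that the linear test functions determine the evolution of the quadratic ones (Proposition 3.1). This forces large groups to stay collapsed, without any analysis of the regularized system at the scale $\varepsilon$. The second is that the process leaves the diagonal through a sphere of directions, and we show that it forgets its direction while crossing infinitely many scales. Arguments of this last kind go back to Bass and Pardoux [2] and Taylor and Williams [18].

Section 2 states the martingale problem and the main theorems. Sections 3 to 6 prove uniqueness, and Section 7 proves existence and convergence. Section 8 describes the mergers. Section 9 treats the limit $N\to\infty$. For the singular planar system, the results on that limit known to us require $\theta\le2$: see [7], Bresch, Jabin and Wang [3], who obtain rates on the torus, and Tardy [17]. Ours holds for all $\theta$, without a rate.

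**2. A martingale problem for colliding particles.** Write $[N]=\{1,\dots,N\}$. The *clusters* of $x\in(\mathbf R^d)^N$ are the classes of the equivalence relation $x_i=x_j$ on $[N]$. Put

$$n_*=\max\{2,\lceil d/\beta\rceil\}.$$

Call $K\subset[N]$ *light* if $2\le|K|<n_*$, and *heavy* if $|K|\ge n_*$. Thus $\delta(|K|)>0$ for light $K$, while $\beta|K|\ge d$ for heavy $K$. For nonempty $K$ define

$$\bar x_K=\frac1{|K|}\sum_{i\in K}x_i,\qquad R_K(x)=\sum_{i\in K}|x_i-\bar x_K|^2,\qquad s_K(x)=\min_{i\in K,\,j\notin K}|x_i-x_j|,$$

with $s_{[N]}=\infty$. The open set $U_K=\{s_K>0\}$ consists of the configurations in which $K$ is a union of clusters. We abbreviate $R_{[N]}$ to $R$, and call $D=\{R=0\}$ the diagonal.

Because $\kappa$ is odd, the linear function $\sum_{i\in K}x_i$ does not feel the forces within $K$. Its drift is therefore smooth on $U_K$, whatever collisions take place inside $K$.

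DEFINITION 2.1. A *solution* starting from $x$ is a pair $(X,B)$ of continuous adapted processes on a filtered probability space. We require that $X(0)=x$, that $B$ is a standard Brownian motion in $(\mathbf R^d)^N$ for this filtration, and that the following hold almost surely.

(M1) For every nonempty $K$ and every interval $[s,t]$ throughout which $X\in U_K$,

$$\sum_{i\in K}\big(X_i(t)-X_i(s)\big)=\sum_{i\in K}\big(B_i(t)-B_i(s)\big)-\beta\int_s^t\sum_{i\in K,\,j\notin K}\kappa(X_i-X_j)\,du .$$

(M2) The set of times at which $X$ has a light cluster has Lebesgue measure zero.

If $K$ remains a cluster, (M1) says that it moves as a particle of mass $|K|$ with diffusivity $1/|K|$. The definition does not require heavy clusters to persist; we shall prove that they do.

Translations and Brownian scaling take solutions to solutions. Since (M1) and (M2) are local properties of paths, two standard operations for martingale problems [16, Chapter 6] are also available. The conditional law of a solution after a stopping time $\tau$, with $B$ restarted from zero, is almost surely a solution from $X(\tau)$. Conversely, a solution stopped at $\tau$ can be spliced with a measurable family of solutions starting from $X(\tau)$.

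THEOREM 2.1. *Let $d\ge2$, $\beta>0$ and $N\ge1$.*

(i) *There is a solution from every $x$, and the law $\mathbf P_x$ of $(X,B)$ is unique. The map $x\mapsto\mathbf P_x$ is weakly continuous, and $X$ is strong Markov.*

(ii) *Almost surely, once the members of a heavy set occupy the same point, they do so at all later times.*

(iii) *If $N\ge n_*$, then $\mathbf P_x(X(t)\in D)\ge\exp(-R(x)/2t)$ for all $t>0$.*

By a *regularization* we mean a family of bounded, odd, measurable maps $\kappa_\varepsilon:\mathbf R^d\to\mathbf R^d$ such that

$$(2.1)\qquad |z|\,|\kappa_\varepsilon(z)|\le1,\qquad \kappa_\varepsilon\to\kappa\ \text{ locally uniformly on }\mathbf R^d\setminus\{0\}\text{ as }\varepsilon\to0.$$

An example is $z/(|z|^2+\varepsilon^2)$. Let $\mathbf P^\varepsilon_x$ be the law of $(X,B)$ when $X$ solves (1.1) from $x$ with $\kappa_\varepsilon$ in place of $\kappa$. Convergence of laws refers to locally uniform convergence of paths.

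THEOREM 2.2. *For any regularization, if $\varepsilon_m\to0$ and $x_m\to x$, then $\mathbf P^{\varepsilon_m}_{x_m}\to\mathbf P_x$.*

COROLLARY 2.1. *Every weak solution of (1.1) from $x$, with each $\kappa(X_i-X_j)$ locally integrable in time, has law $\mathbf P_x$.*

PROOF. Summing (1.1) over $K$ gives (M1). Each coordinate of $X_i-X_j$ is a continuous semimartingale with quadratic variation $2t$. By the occupation time formula it spends no time at zero, which gives (M2). $\square$

By splicing, a solution of (1.1) given only up to a stopping time is likewise an initial segment of the process in Theorem 2.1.

**3. The dispersion of a cluster.** Let $c_K(x)$ be the number of distinct points among $(x_i;\,i\in K)$. For $x\in U_K$ put

$$\delta_K(x)=d\,(c_K(x)-1)-\beta\,\#\{(i,j)\in K^2:x_i\ne x_j\},$$

$$e_K(x)=-2\beta\sum_{i\in K,\,j\notin K}(x_i-\bar x_K)\cdot\kappa(x_i-x_j).$$

When the points are distinct, $\delta_K(x)=\delta(|K|)$. Both $\delta_K$ and $e_K$ vanish when $R_K=0$. Since $\sum_{i\in K}(x_i-\bar x_K)=0$ and $|\kappa(z)-\kappa(z')|=|z-z'|/(|z||z'|)$, we have

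$$(3.1)\qquad |e_K|\le C\,R_K/s_K^2,$$

with $C$ depending only on $N$ and $\beta$. Define the local martingale

$$M_K(t)=2\sum_{i\in K}\int_0^t(X_i-\bar X_K)\cdot dB_i ,$$

which satisfies $d\langle M_K\rangle=4R_K(X)\,dt$.

PROPOSITION 3.1. *Let $(X,B)$ be a solution. Almost surely, for every nonempty $K$ and every interval $[s,t]$ throughout which $X\in U_K$,*

$$(3.2)\qquad R_K(X(t))-R_K(X(s))=M_K(t)-M_K(s)+\int_s^t(\delta_K+e_K)(X(u))\,du .$$

PROOF. Say that (3.2) holds on an open set $O$ if it holds for all intervals throughout which $X\in O$. This property passes to finite unions of open sets, by subdividing intervals. To verify it, we may start at a rational time and stop on leaving a compact subset of $O$, so Itô's formula is available.

We use induction on $|K|$, the case $|K|=1$ being trivial. Let $K$ be the disjoint union of nonempty sets $I$ and $J$. Then

$$R_K=R_I+R_J+Q,\qquad Q=\frac{|I||J|}{|K|}\,|\bar x_I-\bar x_J|^2 .$$

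On $U_I\cap U_J$, condition (M1) makes $\bar X_I$ and $\bar X_J$ semimartingales. Itô's formula shows that the differential of $Q(X)$ is

$$2(\bar X_I-\bar X_K)\cdot|I|\,d\bar X_I+2(\bar X_J-\bar X_K)\cdot|J|\,d\bar X_J$$

plus a drift equal to the constant $d$. Add (3.2) for $I$ and for $J$. The martingale parts sum to $M_K$, and the drifts sum to

$$\delta_I+\delta_J+d+e_K-2\beta\sum_{i\in I,\,j\in J}(x_i-x_j)\cdot\kappa(x_i-x_j).$$

The last sum equals $|I||J|$, so the total is $\delta_K+e_K$. The sets $U_I\cap U_J$ cover $U_K\cap\{R_K>0\}$. Hence (3.2) holds on that set.

To cross $\{R_K=0\}$ we use the functions of Yamada and Watanabe [20]. Choose $f_m\in C^2[0,\infty)$, vanishing near zero, with $f_m'=1$ on $[1/m,\infty)$ and $0\le rf_m''(r)\le1/m$. Start at a rational time and stop on leaving a compact subset of $U_K$. Then

$$df_m(R_K)=f_m'(R_K)\,\big(dM_K+(\delta_K+e_K)\,dt\big)+2R_Kf_m''(R_K)\,dt .$$

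Indeed, this is Itô's formula while $R_K>0$, and both sides vanish while $R_K$ is small. Let $m\to\infty$. The last term tends to zero, and $f_m'(R_K)\to\mathbf 1_{(R_K>0)}$ boundedly. Since $\delta_K+e_K$ and the integrand of $M_K$ vanish on $\{R_K=0\}$, we obtain (3.2) on $U_K$. $\square$

PROPOSITION 3.2. *Every solution has properties* (ii) *and* (iii) *of Theorem 2.1. If $2\le N<n_*$, then $R(X)$ is a squared Bessel process of dimension $\delta(N)>0$.*

PROOF. Let $K$ be heavy. We claim that $\delta_K(X(t))\le0$ for almost every $t$ with $X(t)\in U_K$. By (M2) we may suppose that all clusters are singletons or heavy. If those in $K$ are all singletons, then $\delta_K=\delta(|K|)\le0$. Otherwise $K$ contains a heavy cluster $H$ and some number $k\ge0$ of others, and

$$\delta_K\le dk-2\beta|H|k\le0 .$$

Start at a rational time and stop when $s_K\le\eta$. By (3.1) and (3.2), $e^{-Ct/\eta^2}R_K(X(t))$ is then a nonnegative local supermartingale. So it cannot leave zero after reaching it. This holds almost surely for all heavy $K$, rational starting times and rational $\eta>0$ simultaneously.

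Suppose now that $R_H(X)$, for some heavy $H$, vanishes at one time and is positive at a later time. Let $t$ be its last zero before the later time, and let $K$ be the cluster of $X(t)$ containing $H$. Then $K$ is heavy, $X\in U_K$ near time $t$, and $R_K(X)$ leaves zero at $t$. This has just been excluded, which proves (ii).

If $N\ge n_*$, put $\lambda(u)=1/(2(t-u)+a)$ with $a>0$. Since $\lambda'=2\lambda^2$ and $\delta_{[N]}\le0$, the process $\exp(-\lambda(u)R(X(u)))$ is a submartingale on $[0,t]$. Taking expectations and letting $a\downarrow0$ gives (iii).

If $2\le N<n_*$, then by (M2) the particles are distinct at almost all times. Thus $R(X)$ has drift $\delta(N)$ and quadratic variation $4R(X)\,dt$, which identifies it. $\square$

**4. The process up to its first total collision.** For $N=1$, (M1) says that $X=x+B$. In this section and the next two we fix $N\ge2$ and assume that

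$$(4.1)\qquad \text{Theorem 2.1 holds for systems of fewer than }N\text{ particles.}$$

We write $X_I=(X_i;\,i\in I)$, and similarly $B_I$. The first step is the argument of [10, Proposition 4.1].

PROPOSITION 4.1. *Let $I,J$ be a partition of $[N]$ into nonempty sets. Suppose that $(X_I,B_I)$ and $(X_J,B_J)$ are solutions for $|I|$ and $|J|$ particles, relative to one filtration in which $B$ is a Brownian motion. Then they are independent.*

PROOF. We use the Jacod–Yor theorem (see [15, Section IV.3]) in the following form. Suppose that no other probability measure, absolutely continuous with respect to a given one, keeps a Brownian motion a martingale. Then every square integrable variable is its mean plus a stochastic integral against that Brownian motion.

Apply this on the path space of $(X_I,B_I)$. An absolutely continuous measure preserves (M1), (M2), the starting point and the quadratic variation of $B_I$. If it keeps $B_I$ a martingale, it is therefore a solution, and by (4.1) it equals the original law.

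So a bounded functional $F$ of $(X_I,B_I)$ is $\mathbf E F$ plus an integral against $B_I$. Likewise a bounded functional $G$ of $(X_J,B_J)$ is $\mathbf EG$ plus an integral against $B_J$. These integrals are orthogonal in the common filtration, so $\mathbf E[FG]=\mathbf EF\,\mathbf EG$. $\square$

LEMMA 4.1. *Let $I,J$ be as above, and let $(X,B)$ be a solution, governed by $\mathbf P$, with $s_I(X(0))>\eta>0$. For $h>0$ put*

$$\tau=h\wedge\inf\{t:s_I(X(t))\le\eta\}.$$

*There is an equivalent measure $\mathbf Q=Z\cdot\mathbf P$, with $\mathbf E(Z-1)^2\le e^{Ch/\eta^2}-1$, under which $X_I$ and $X_J$ evolve until $\tau$ as independent solutions for $|I|$ and $|J|$ particles. Moreover the law under $\mathbf P$ of $(X,B)$ stopped at $\tau$ is uniquely determined.*

PROOF. Let $b(x)$ be the part of the drift in (1.1) that comes from pairs with one member in $I$ and one in $J$. It is bounded by $C/\eta$ until $\tau$. Put

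$$\tilde B(t)=B(t)+\int_0^{t\wedge\tau}b(X)\,du,\qquad Z=\exp\Big(-\int_0^\tau b(X)\cdot dB-\frac12\int_0^\tau|b(X)|^2du\Big).$$

The bound on $Z$ is standard, and $\tilde B$ is a Brownian motion under $\mathbf Q$.

Until $\tau$, the pairs $(X_I,\tilde B_I)$ and $(X_J,\tilde B_J)$ satisfy (M1) and (M2) for the smaller systems. After $\tau$, continue them by conditionally independent solutions, which exist by (4.1). Proposition 4.1 identifies the law of the result as a product of two known laws.

Finally, both $B$ stopped at $\tau$ and

$$Z^{-1}=\exp\Big(\int_0^\tau b(X)\cdot d\tilde B-\frac12\int_0^\tau|b(X)|^2du\Big)$$

are functionals of $(X,\tilde B)$ stopped at $\tau$. This gives the last assertion. $\square$

Let $Y=(X_i-\bar X_{[N]};\,i\in[N])$. It takes values in $E=\{y:\sum_iy_i=0\}$, and $|Y|^2=R(X)$. Put $T_r=\inf\{t:|Y(t)|=r\}$, so that $T_0$ is the hitting time of the diagonal.

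PROPOSITION 4.2. *The law of a solution from $x$, stopped at $T_0$, is uniquely determined and depends measurably on $x$.*

PROOF. Fix $r>0$ and put $2\eta=rN^{-3/2}$. If $R(x)\ge r^2$, then some nonempty proper subset $I$ has $s_I(x)\ge2\eta$. For otherwise the graph joining particles at distance less than $2\eta$ would be connected, giving $R(x)<N(2N\eta)^2=r^2$.

Choose the first such $I$ in a fixed ordering, and apply Lemma 4.1 with $h=1$. Condition on the past at $\tau$, and repeat for as long as $R\ge r^2$ at the end of a step. Each step either lasts one unit of time or moves some particle by at least $\eta/2$. By continuity of paths, the steps do not accumulate.

This determines the law, measurably in $x$, until $|Y|$ first falls to $r$ or below. Now let $r\downarrow0$. $\square$

**5. Escaping from a total collision.** In this section $2\le N<n_*$. Let $S$ be the unit sphere of $E$. The next result takes the place of [10, Theorem 3.1].

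THEOREM 5.1. *There is a probability measure $\nu$ on $S$ with the following property. For every solution starting on the diagonal and every $r>0$, the time $T_r$ is finite and $Y(T_r)/r$ has law $\nu$.*

Events that are decided before $T_0$ have well-defined probabilities by Proposition 4.2, and we already write $\mathbf P_y$ for these. By Proposition 3.2, the number $q=\mathbf P_y(T_2<T_0)$ is positive and is the same for all $y\in S$. Define a Markov kernel on $S$ by

$$\Gamma(y,A)=q^{-1}\,\mathbf P_y\big(T_2<T_0,\ Y(T_2)\in2A\big).$$

We shall use Proposition 7.1, whose proof is independent of Sections 3 to 6. It provides a weakly compact set $\mathcal L$ of solutions that contains one starting from each point of $S$.

LEMMA 5.1. *There is a nonzero measure $\nu_0$ on $S$ such that $\Gamma(y,\cdot)\ge\nu_0$ for every $y\in S$.*

PROOF. Let $G_\eta$ be the event that, at some time before $|Y|$ leaves $(1/2,3/2)$, all pairwise distances exceed $\eta$. It is open in path space. For each law in $\mathcal L$, (M2) shows that the probability of $G_\eta$ increases to $1$ as $\eta\downarrow0$. The probability of an open set is lower semicontinuous in the law. So, by compactness, there is one $\eta>0$ with $\mathbf P_y(G_\eta)>1/2$ for all $y\in S$.

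Let $O$ be the set of $y\in E$ with $|y|<2$ and with distinct components. It is a ball with finitely many subspaces of codimension $d\ge2$ removed, and so is connected. While in $O$, the process $Y$ is a Brownian motion in $E$ with a smooth drift, by (M1) for singletons.

For a Borel set $A\subset S$, let $h_A(y)$ be the probability that this diffusion, started from $y$, leaves $O$ through $2A$. This is a nonnegative harmonic function for its generator. Fix $y_0\in O$. Harnack's inequality gives $c>0$, independent of $A$, such that $h_A\ge c\,h_A(y_0)$ on the compact set

$$\{y\in E:\ 1/2\le|y|\le3/2,\ \min_{i\ne j}|y_i-y_j|\ge\eta\}.$$

On $G_\eta$ this set is reached before $T_0\wedge T_2$. Hence

$$\Gamma(y,A)\ge\tfrac12\,c\,h_A(y_0)=:\nu_0(A).$$

By the support theorem, the diffusion follows the ray through $y_0$ to the outer sphere with positive probability. So $\nu_0(S)>0$. $\square$

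PROOF OF THEOREM 5.1. Finiteness of $T_r$ follows from Proposition 3.2. By Lemma 5.1 and Doeblin's theorem, there is a probability measure $\nu$ such that $\Gamma^n(y,\cdot)\to\nu$ in total variation, uniformly in $y$.

Fix $n\ge1$. Begin an *attempt* when $|Y|$ reaches $2^{-n}r$, and end it when $|Y|$ next reaches $0$ or $r$. If it ends at $0$, wait for $|Y|$ to reach $2^{-n}r$ again and begin another. By continuity, some attempt ends at $T_r$.

Condition on the past at the start of an attempt, at which $Y/|Y|=y$. By Proposition 4.2, scaling, and conditioning at each doubling of the radius, the attempt ends in the set $rA$ with probability $q^n\Gamma^n(y,A)$. Summing over attempts shows that the law of $Y(T_r)/r$ is a mixture of the measures $\Gamma^n(y,\cdot)$. Let $n\to\infty$. $\square$

**6. Uniqueness in law.** We now complete the inductive step.

PROPOSITION 6.1. *Under* (4.1), *all solutions for $N$ particles from a given point have the same law.*

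PROOF. By (M1) for $K=[N]$,

$$(6.1)\qquad X_i(t)=Y_i(t)+\bar x_{[N]}+\bar B_{[N]}(t).$$

So it is enough to determine the law of $(Y,B)$. Until $T_0$ this is done by Proposition 4.2.

Suppose first that $N\ge n_*$. After $T_0$, the process $Y$ stays at zero by Proposition 3.2, and the increments of $B$ form a Brownian motion independent of the past. This determines the law.

Suppose next that $N<n_*$, and fix $r>0$. Let $\sigma_0=T_0$. Let $\tau_k$ be the first time after $\sigma_k$ at which $|Y|=r$, and $\sigma_{k+1}$ the first zero of $Y$ after $\tau_k$. Consider the piece

$$\big(Y(\tau_k+t),\ B(\tau_k+t)-B(\tau_k)\big),\qquad 0\le t\le\sigma_{k+1}-\tau_k .$$

Condition on the past at $\sigma_k$, supposing this time finite. By Theorem 5.1, $Y(\tau_k)/r$ has law $\nu$. By Proposition 4.2 and translation invariance, the rest of the piece has a law determined by $Y(\tau_k)$. Thus the pieces form an independent, identically distributed sequence, ended at the first piece of infinite length if there is one. This sequence is independent of the path before $\sigma_0$, and its law is the same for every solution.

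Delete the intervals $[\sigma_k,\tau_k)$, and let $\chi_r$ be the indicator of the times retained. Let $a_r$ be the right-continuous inverse of $t\mapsto\int_0^t\chi_r\,du$, and put

$$Y^r=Y\circ a_r,\qquad B^r=\Big(\int_0^\cdot\chi_r\,dB\Big)\circ a_r .$$

This pair is obtained by concatenating the initial segment and the pieces. Hence its law is the same for every solution.

The time deleted from $[0,t]$ is at most the time spent in $\{|Y|\le r\}$. By (M2) this tends to zero almost surely as $r\downarrow0$. Consequently $a_r(t)\to t$ locally uniformly, and $\int_0^\cdot(1-\chi_r)\,dB\to0$ locally uniformly in probability. So $(Y^r,B^r)\to(Y,B)$ in probability, and the law of the limit is determined. $\square$

**7. Regularized systems and the proof of existence.** Fix a regularization. For a $C^2$ function $\varphi$ on $\mathbf R^d$, oddness of $\kappa_\varepsilon$ shows that under $\mathbf P^\varepsilon_x$ the drift of $\sum_i\varphi(X_i)$ is

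$$(7.1)\qquad \frac12\sum_i\Delta\varphi(X_i)-\frac\beta2\sum_{i,j}\big(\nabla\varphi(X_i)-\nabla\varphi(X_j)\big)\cdot\kappa_\varepsilon(X_i-X_j).$$

By (2.1) this is bounded by $C\|\nabla^2\varphi\|_\infty$, uniformly in $\varepsilon$. The symmetrization is classical for (1.2); see Poupaud [14].

PROPOSITION 7.1. *Let $\mathcal K$ be a compact set of configurations. The laws $\mathbf P_x^\varepsilon$, for $x\in\mathcal K$ and $\varepsilon>0$, are tight. Every limit of a sequence $\mathbf P^{\varepsilon_m}_{x_m}$, with $\varepsilon_m\to0$ and $x_m\to x$ in $\mathcal K$, is a solution from $x$. The set of all such limits is compact and contains a solution from each point of $\mathcal K$.*

PROOF. Choose a smooth $\psi:\mathbf R^d\to[0,1]$ with $\psi(0)=0$ and $\psi=1$ outside the open unit ball. Given a bounded stopping time $\tau$ and $a>0$, put

$$\varphi(z)=\prod_j\psi\big((z-X_j(\tau))/a\big).$$

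The sum $\sum_i\varphi(X_i)$ is nonnegative, vanishes at time $\tau$, and has drift at most $C/a^2$. It is at least $1$ when some particle lies outside all the open balls of radius $a$ about the points $X_j(\tau)$. A particle that stays within these balls remains in one component of their union, and so moves by at most $2Na$. Optional stopping therefore gives

$$\mathbf P^\varepsilon_x\Big(\max_i\sup_{u\le h}|X_i(\tau+u)-X_i(\tau)|>2Na\Big)\le Ch/a^2 .$$

This bounds both the size of $X$ on bounded intervals and its increments after stopping times. Tightness follows from Aldous's criterion [1], the paths being continuous.

Consider a limit as in the statement, and realize the convergence almost surely by Skorokhod's theorem. Independence of the increments of $B$ from the past of $(X,B)$ is preserved in the limit. The regularized systems satisfy (M1) with $\kappa_\varepsilon$. On a compact interval where the limit lies in $U_K$, the integrands converge uniformly. So the limit satisfies (M1).

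For (M2), let $K$ be light and put $\delta=\delta(|K|)>0$. Fix $s\ge0$ and $\eta>0$, and let

$$\tau=(s+1)\wedge\inf\{t\ge s:s_K(X(t))\le\eta\}.$$

In the regularized system $z\cdot\kappa_\varepsilon(z)\le1$. So on $[s,\tau)$ the drift of $R_K$ is at least $\delta-C\sqrt{R_K}$, where $C$ depends on $\eta$ but not on $\varepsilon$. Apply Itô's formula to $a(1-e^{-R_K/a})$, which lies in $[0,a]$. We obtain

$$(7.2)\qquad \delta\,\mathbf E\int_s^\tau e^{-R_K/a}\,dt\le a+\mathbf E\int_s^{s+1}\Big(C\sqrt{R_K}+\frac{2R_K}a\Big)e^{-R_K/a}\,dt .$$

The time $\tau$ is a lower semicontinuous function of the path, and the integrand on the right is bounded and continuous. Hence (7.2) also holds for the limit law.

Now let $a\downarrow0$. The right side tends to zero by bounded convergence, so

$$\mathbf E\int_s^\tau\mathbf 1_{(R_K=0)}\,dt=0 .$$

Every time at which $K$ is a cluster belongs to such an interval $[s,\tau)$ with $s$ and $\eta$ rational. This proves (M2).

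Finally, the set of limits is closed by a diagonal argument, and hence compact by tightness. Taking $x_m=x$ produces a solution from $x$. $\square$

PROOF OF THEOREMS 2.1 AND 2.2. Assume (4.1). Propositions 6.1 and 7.1 give existence and uniqueness for $N$ particles. Tightness and uniqueness then give Theorem 2.2.

If $x_m\to x$, choose $\varepsilon_m\le1/m$ so that $\mathbf P^{\varepsilon_m}_{x_m}$ is within $1/m$ of $\mathbf P_{x_m}$ in the Prokhorov metric. It follows that $\mathbf P_{x_m}\to\mathbf P_x$. The strong Markov property follows from uniqueness and conditioning. Parts (ii) and (iii) are in Proposition 3.2. This completes the induction. $\square$

**8. On the formation of heavy clusters.** Let $\Pi(x)$ be the partition of $[N]$ whose blocks are the heavy clusters of $x$, with all other indices taken as singletons. By Theorem 2.1(ii), $\Pi(X(t))$ becomes coarser with time, and so changes only finitely often. Fournier and Tardy [8] showed, for their planar process with $N>3\theta$, that the first heavy cluster has exactly $n_*$ members. The following result covers every merger.

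THEOREM 8.1. *Almost surely, each block of $\Pi(X)$ created at a positive time is formed either from exactly $n_*$ singletons, or from exactly two blocks of which at least one is heavy.*

PROOF. Call a heavy union of two or more blocks *minimal* if it contains no smaller such union. The minimal unions are exactly those in the statement.

Just before a block $K$ is created, $X$ lies in $U_K$ and $\Pi(X)$ is constant. Conditioning at a rational time and applying Lemma 4.1, we reduce to the case $K=[N]$. So fix a partition $\pi$ for which $[N]$ is a heavy union that is not minimal. Starting from $x$ with $\Pi(x)=\pi$, we must show that, almost surely, $\Pi(X)$ changes strictly before $T_0$.

Let $E_\pi\subset E$ consist of the configurations that are constant on the blocks of $\pi$. A solution from $E_\pi$ has $Y\in E_\pi$ at all times. For $y\in E_\pi$, let $f(y)$ be the probability that $\Pi(X)\ne\pi$ at some time before $|Y|$ leaves $(1/2,2)$. It suffices to show that $f\ge c>0$ on $S\cap E_\pi$. Indeed, scaling and the strong Markov property at the radii $4^{-j}|Y(0)|$ then bound the probability of no change by $(1-c)^k$, for every $k$. By compactness we need only bound $f$ below near each $y_0\in S\cap E_\pi$.

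Suppose first that $\Pi(y_0)\ne\pi$. Then $y_0$ has a heavy cluster $H\ne[N]$ that is not a block of $\pi$. For small $h$ and $y$ near $y_0$, the particles move little by time $h$ with high probability, by continuity of $y\mapsto\mathbf P_y$. The density $Z$ in Lemma 4.1, with $I=H$, is also close to $1$. For an independent system of $|H|$ particles, collapse by time $h$ has probability at least $\exp(-R_H(y)/2h)$. Letting $y\to y_0$ and then $h\to0$ shows that $f(y)\to1$ as $y\to y_0$.

Suppose now that $\Pi(y_0)=\pi$. As $[N]$ is not minimal, there is $y_1\in S\cap E_\pi$ with $\Pi(y_1)\ne\pi$. By the first case, $f>1/2$ on an open neighbourhood $V$ of $y_1$ in $E_\pi$.

Under $\mathbf P_{y_0}$, (M2) gives arbitrarily small times at which the blocks of $\pi$ occupy distinct positions. While this is so, they perform a nondegenerate diffusion with smooth coefficients. The configurations with distinct block positions and $1/2<|y|<2$ form a connected open subset of $E_\pi$, which meets $V$. By the support theorem, $Y$ enters $V$ before $|Y|$ leaves $(1/2,2)$ with positive probability. This event is open among paths in $E_\pi$, so its probability is bounded below for $y$ near $y_0$. The strong Markov property gives the required bound on $f$. $\square$

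**9. The Keller–Segel equation.** Fix $\theta>0$, take $\beta=\theta/N$, and put $\mu^N_t=N^{-1}\sum_i\delta_{X_i(t)}$. By a *bounded solution* of (1.2) on $[0,T]$ we mean a weakly continuous family of uniformly bounded probability densities that satisfies (1.2) in the sense of distributions.

THEOREM 9.1. *Let $\rho$ be a bounded solution on $[0,T]$, and suppose that the deterministic initial measures $\mu^N_0$ converge weakly to $\rho_0$. Then $\mu^N_t\to\rho_t$ in probability, in the bounded Lipschitz metric and uniformly on $[0,T]$. The probability that a heavy cluster forms by time $T$ tends to zero.*

The proof uses the principle that small local mass implies regularity. This is familiar for (1.2), as are the Gaussian test functions below; see Luckhaus, Sugiyama and Velázquez [13] and Wei [19]. We give a version that assumes no regularity of the measures.

PROOF. A heavy cluster persists and carries mass at least $d/\theta$, so the second assertion follows from the first. By Theorem 2.2, we may replace the $N$th system by a regularized one, with $\varepsilon_N\to0$ so fast that the two laws of $\mu^N$ are within $1/N$ of each other.

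By (7.1), $\langle\mu^N,\varphi\rangle$ has drift at most $C\|\nabla^2\varphi\|_\infty$, now uniformly in $N$. Its martingale part has quadratic variation at most $t\|\nabla\varphi\|_\infty^2/N$. Applied to compactly supported functions, and to $\psi(\cdot/a)$ with $a$ large, these bounds give tightness of $\mu^N$ among continuous paths of probability measures. Let $\mu$ be a limit in law.

For $y\ne z$ put $H_\varphi(y,z)=(\nabla\varphi(y)-\nabla\varphi(z))\cdot\kappa(y-z)$. Let $\varphi$ be a smooth, time-dependent function that is bounded together with its derivatives. Then

$$(9.1)\qquad \begin{aligned}\Big|\langle\mu_t,\varphi_t\rangle-\langle\mu_s,\varphi_s\rangle&-\int_s^t\Big(\big\langle\mu_u,(\partial_u+\tfrac12\Delta)\varphi_u\big\rangle-\frac\theta2\iint_{y\ne z}H_{\varphi_u}\,d\mu_u\,d\mu_u\Big)du\Big|\\ &\le\frac\theta2\int_s^t\sum_y|\nabla^2\varphi_u(y)|\,\mu_u(\{y\})^2\,du .\end{aligned}$$

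To see this, split the double sum in (7.1) using a continuous cutoff between $|y-z|=a$ and $|y-z|=2a$. The far part converges as $N\to\infty$. In the near part, each term is bounded by the cutoff times the supremum of $|\nabla^2\varphi|$ over the ball $B(y,2a)$. Let $N\to\infty$ and then $a\downarrow0$. By separability, (9.1) holds almost surely for all the test functions used below at once. We argue on that event.

Let $t_1$ be the supremum of the times $t$ such that $\mu=\rho$ on $[0,t]$, and suppose that $t_1<T$. For $t_2\in(t_1,T]$ put

$$\omega(r)=\sup_{t_1\le t\le t_2}\ \sup_x\ \mu_t(B(x,r)),\qquad A(r)=\int_r^\infty\frac{\omega(v)}{v^2}\,dv .$$

Let $\eta\in(0,1)$. Since $\mu_{t_1}$ has a bounded density and $\mu$ is continuous, we can choose $\ell_0$ and then $t_2$ so that $\omega(\ell_0)\le\eta$ and $t_2-t_1\le r_0^2/2$, where $r_0=\eta\ell_0$. Then

$$(9.2)\qquad A(r)\le\eta/r+1/\ell_0\le2\eta/r\qquad\text{for }r\le r_0 .$$

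Fix $t\in[t_1,t_2]$, $x\in\mathbf R^d$ and $\ell\le r_0/2$. In (9.1), with $s=t_1$, take the backward heat kernel

$$\varphi_u(y)=(\ell/r)^d\exp(-|y-x|^2/2r^2),\qquad r^2=\ell^2+t-u .$$

With $G(y)=\exp(-|y-x|^2/8r^2)$ we have

$$|H_{\varphi_u}(y,z)|\le C\,(\ell/r)^d\,\frac{G(y)+G(z)}{r\max(r,|y-z|)},$$

and the same expression at $z=y$ bounds $|\nabla^2\varphi_u(y)|$. A covering by balls of radius $r$ gives $\langle\mu_u,G\rangle\le C\omega(r)$. Also

$$\int\frac{\mu_u(dz)}{\max(r,|y-z|)}\le A(r).$$

Finally, $\varphi_t\ge e^{-1/2}$ on $B(x,\ell)$, and $\langle\mu_{t_1},\varphi_{t_1}\rangle\le C\|\rho\|_\infty\ell^d$.

Change variable from $u$ to $r$, and take the supremum over $t$ and $x$. The function $g(\ell)=\omega(\ell)/\ell^d$ then satisfies

$$(9.3)\qquad g(\ell)\le C_1+C_2\,\theta\int_\ell^{r_0}g(r)A(r)\,dr,\qquad 0<\ell\le r_0 .$$

Here $C_2$ depends only on $d$, and $C_1$ has been enlarged to cover $\ell>r_0/2$.

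Take $\eta$ so small that $2C_2\theta\eta\le1/2$. By (9.2) and Gronwall's inequality, applied downwards from $r_0$, we have $g(\ell)\le C_1(r_0/\ell)^{1/2}$. Since $d\ge2$, it follows that $A(0)<\infty$. A second use of (9.3) shows that $g$ is bounded.

Thus $\mu$ has a bounded density on $[t_1,t_2]$. The right side of (9.1) vanishes, and $\mu$ is a bounded solution of (1.2) on that interval. Put $w=\mu-\rho$ and $\|w\|=\|w\|_1+\|w\|_\infty$. As $\|\kappa*w\|_\infty\le C\|w\|$, Duhamel's formula gives

$$\|w_t\|\le C\int_{t_1}^t(t-u)^{-1/2}\,\|w_u\|\,du .$$

Hence $w=0$ on $[t_1,t_2]$, contrary to the choice of $t_1$. So $\mu=\rho$ on $[0,T]$. $\square$

Two questions are left open. We have proved uniqueness in law, and make no claim about pathwise uniqueness. Also, although the measures $\mu^N$ are defined and tight for all time, we have identified their limit only before blow-up. Afterwards, (9.1) restricts the possible limits in the same way as in the theory of measure solutions of Poupaud [14] and Dolbeault and Schmeiser [5]. We do not know whether the particle system selects one continuation among these.
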